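\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{condi}{Condition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\w}{\mathsf w}
\newcommand{\bi}{\mathbf i}
\newcommand{\bn}{\mathbf n}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\ep}{\varepsilon}

\title[Hyperbolic maps with holes of arbitrary size]{Yaglom limits and conditional normal approximations for hyperbolic maps with holes of arbitrary size}
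\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Open dynamical systems; Anosov diffeomorphisms; Young towers; Yaglom limit; Conditional central limit theorem}
\subjclass[2020]{37A50, 37D20, 37D25, 60F05, 37C30}

\begin{document}

\begin{abstract}
We study hyperbolic maps with a hole that need be neither small nor Markov. Let $T$ be a transitive $C^2$ Anosov diffeomorphism or expanding map in any dimension, and let the hole be a sublevel set $\{\rho<r\}$ of a H\"older function, for instance a ball of radius $r$. For every $r$ outside a set of Hausdorff dimension zero, unless all orbits escape in bounded time, we obtain the exact asymptotics of the survival probability, the Yaglom limit up to a finite period, and an approximation of conditioned Birkhoff sums by an explicit Gaussian mixture with error $O(N^{-1/2})$. The exceptional set cannot be removed. The same holds for maps having a Young tower with exponential tails, such as dispersing billiards and H\'enon maps, as long as the escape rate is smaller than the tail exponent. The tower need not respect the hole. For small holes with a thin boundary there are no exceptions, and the mixture is a single Gaussian.
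\end{abstract}
\maketitle

\section{Introduction}

An open dynamical system consists of a map and a set, the hole, in which orbits are discarded. One asks three questions about the orbits still present at time $N$: how many there are, where they are, and how their Birkhoff sums are distributed. The expected answers are an asymptotic formula for the survival probability, a Yaglom limit, and a conditional Central Limit Theorem (CLT). The purpose of this paper is to answer all three for hyperbolic maps in any dimension, without assuming that the hole is small or adapted to a Markov partition.

The theory began with Markov holes \cite{PY,CM}, and the conditional CLT for subshifts of finite type is due to Collet and Mart\'inez \cite{CoM}. Yaglom limits for non-Markov holes have been obtained under a smallness assumption for Anosov and piecewise hyperbolic maps of surfaces \cite{CMT,DL}, and under quantitative conditions on the hole for Lasota--Yorke maps \cite{LM}. Multimodal maps and billiards with small holes were treated in \cite{BDM,DWY10} by building a Young tower that respects the given hole. See \cite{DY} for a survey. For general holes in Anosov diffeomorphisms, the results of \cite{DWY12,DW} identify the exponential escape rate under generic conditions, but they do not describe the conditioned measures.

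Conditional limit theorems have been developed further in the past year. Lepp\"anen, Nakajima and Nakano \cite{LNN} proved a functional correlation bound, and deduced normal approximations, for random Lasota--Yorke maps with holes. Atnip, Froyland, Gonz\'alez-Tokman, Nakano and Vaienti \cite{AFGNV} derived a range of conditional limit laws, including a Berry--Esseen theorem, in an abstract setting. Both papers assume a spectral gap for the open transfer operator. Intermittent interval maps are studied in \cite{WS}. What is missing is a source of spectral information for large holes in higher dimensions.

Our approach has two steps. First, a given orbit segment passes very close to the boundary of $\{\rho<r\}$ for only a small set of $r$. Hence, for most $r$, such segments are exponentially rare \emph{among the survivors}, however rare the survivors are. Second, a covering argument shows that most surviving orbits then have many times at which survival in the past decouples from survival in the future. These times form a renewal structure with finitely many states and exponential tails. We obtain:
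\begin{enumerate}
\item exact survival asymptotics, Yaglom limits and a conditional Berry--Esseen theorem for all $r$ outside a set of Hausdorff dimension zero, with no restriction on the size of the hole when the map is uniformly hyperbolic;
\item the same conclusions, with a single Gaussian limit, for every small hole with a thin boundary in any system having a Young tower with exponential tails.
\end{enumerate}
To our knowledge, (1) is new even for a hyperbolic automorphism of the two-torus with a disc as the hole. We treat autonomous systems only. The quenched random setting of \cite{LNN} is not addressed.

Several ingredients have precedents. The principle that a small boundary pressure yields a good Markov structure comes from the work of Buzzi and Sarig \cite{BS,Bu}. Choosing a typical level set is a classical device in smooth ergodic theory, and typical holes appear in \cite{DW}. We use operator renewal equations as in \cite{Sa}, together with the Nagaev--Guivarc'h perturbation method. The decomposition into components parallels the one for Markov holes in \cite{CM}.

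Section~\ref{s:setup} gives the setting and examples, and Section~\ref{s:main} states Theorems~\ref{A} and~\ref{B}. Section~\ref{s:A} reduces Theorem~\ref{A} to an abstract theorem, which is proved in Section~\ref{s:abs}. Section~\ref{s:B} proves Theorem~\ref{B}, and Section~\ref{s:ex} checks the examples.

\section{Setup and standing assumptions}\label{s:setup}

We describe a symbolic model that covers uniformly hyperbolic maps and Young towers at once. Conditions~1--3 concern the closed system only. The letters $C$ and $c$ denote positive constants that may change from line to line.

\subsection{The symbolic model}
Let $\cA$ be the finite or countable set of edges of a strongly connected directed graph with finitely many vertices. Edges are called letters and finite paths are called words. Let $\Sigma\subset\cA^{\ZZ}$ and $\Sigma^+$ be the spaces of two-sided and one-sided infinite paths, and let $\sigma$ be the shift. We write $x_J=(x_i)_{i\in J}$, and $[w]$ for the cylinder of a word $w$. For some $\theta\in(0,1)$, give $\Sigma^+$ the metric $d_\theta(y,y')=\theta^{\min\{i:\,y_i\ne y_i'\}}$.

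\begin{condi}
The measures $\mu$ and $m$ are probability measures of full support on $\Sigma$ with the following properties.
\begin{itemize}
\item \emph{Gibbs condition}: $\mu$ is $\sigma$-invariant, and the transfer operator of its marginal $\mu^+$ on $\Sigma^+$ has the form $u\mapsto\sum_{a:\,ay\in\Sigma^+}g(ay)u(ay)$, where $|\log g(ay)-\log g(ay')|\le Cd_\theta(y,y')$.
\item \emph{Initial condition}: under $m$, the conditional law of $x_{[0,\infty)}$ given $x_{(-\infty,0)}$ has a density with respect to $\mu^+$. Its logarithm is Lipschitz, with a uniform constant, on the set of all paths that can follow $x_{-1}$.
\end{itemize}
\end{condi}

Put $g_k=\prod_{i<k}g\circ\sigma^i$. For words $w$ of length $k$, the functions $y\mapsto\log g_k(wy)$ are uniformly Lipschitz, and $g_k(wy)\asymp\mu[w]$. It follows that $m=\mu$ is an allowed choice. It also follows that the conditional law of $x_{[k,\infty)}$ given $x_{(-\infty,k)}$ has the property in the initial condition, uniformly in $k\ge0$. In particular there is $C_0\ge1$ such that, for $m'\in\{m,\mu\}$ and $k\ge0$,
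\begin{equation}\label{eq:qi}
\int u\,u'\,dm'\le C_0\int u\,dm'\int u'\,d\mu
\end{equation}
whenever $u\ge0$ depends only on $x_{(-\infty,k)}$ and $u'\ge0$ only on $x_{[k,\infty)}$. Condition~1 remains true when $\theta$ is increased.

Given $\tau:\cA\to\{1,2,\dots\}$, let $\Delta=\{(x,j):x\in\Sigma,\ 0\le j<\tau(x_0)\}$. The tower map $F$ sends $(x,j)$ to $(x,j+1)$ if $j+1<\tau(x_0)$, and to $(\sigma x,0)$ otherwise. The points $(\sigma^kx,j)$ form the $k$th \emph{column} of $x$. Let $m_\Delta$ and $\mu_\Delta$ be the products of $m$ and $\mu$ with counting measure. For a word $w$, let $\tau(w)$ be the sum of $\tau$ over its letters. Let $p_0$ be the greatest common divisor of $\tau(w)$ over all closed paths $w$.

\begin{condi}
The tail exponent $\alpha_\infty:=\sup\{s:\int e^{s\tau(x_0)}\,d\mu<\infty\}$ is positive, possibly infinite.
\end{condi}

\begin{condi}
The map $T$ is a Borel map of a compact metric space $M$. There are $\vartheta\in(0,1)$ and $\pi:\Delta\to M$ such that $\pi\circ F^n=T^n\circ\pi$ holds $m_\Delta$-a.e.\ for all $n\ge0$, and
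\[
\operatorname{dist}\bigl(\pi(x,j),\pi(y,j)\bigr)\le C\vartheta^{\,n+\min\{j,\,\tau(x_0)-j\}}\qquad\text{if } n\ge0\text{ and }x_{[-n,n]}=y_{[-n,n]}.
\]
\end{condi}

\subsection{Holes and conditioned measures}
Let $\mu_T$ be the normalization of $\pi_*\mu_\Delta$. The initial distribution is a probability measure $\zeta=\psi\cdot\pi_*m_\Delta$, where $\psi>0$ is H\"older on $M$. For a Borel set $H\subset M$, put
\[
X_N=\bigcap_{n=0}^{N-1}T^{-n}(M\setminus H),\qquad \zeta_N=\zeta(\,\cdot\mid X_N),\qquad
\underline\alpha(H)=\liminf_{N\to\infty}-\frac1N\log\zeta(X_N).
\]
The number $\underline\alpha(H)$ is the lower escape rate. We write $S_Nf=\sum_{n<N}f\circ T^n$, and use the same notation for sums along $F$. Let $\tilde H=\pi^{-1}H$, and let $\tilde X_N\subset\Delta$ be the set of points whose first $N$ positions avoid $\tilde H$.

\subsection{Examples}

\begin{pro}\label{p:ex}
Conditions 1--3 hold in the following cases.
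\begin{enumerate}
\item $T$ is a transitive $C^2$ Anosov diffeomorphism, or a $C^2$ expanding map, of a compact connected manifold, and $\zeta$ has a positive H\"older density with respect to either the volume or the SRB measure. Here $\tau\equiv1$, $\alpha_\infty=\infty$, $p_0=1$, and $\pi\circ F=T\circ\pi$ everywhere.
\item $T$ satisfies the axioms (P1)--(P5) of Young \cite{Y} with an exponential tail for the return time, $m=\mu$, and $\mu_T$ is the resulting SRB measure.
\end{enumerate}
\end{pro}

Case (2) includes planar dispersing billiards with finite horizon \cite{Y} and H\'enon maps with Benedicks--Carleson parameters \cite{BY}. The proof is given in Section~\ref{s:ex}.

\section{Main results}\label{s:main}

A large hole can split the surviving set into several pieces with the same escape rate, which we call \emph{phases}. A surviving orbit may pass through several phases in succession. Our first theorem allows for this.

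\begin{thmx}\label{A}
Suppose that Conditions 1--3 hold. Let $\rho:M\to\RR$ be H\"older and put $H_r=\{\rho<r\}$. There is a set $\cE\subset\RR$ of Hausdorff dimension zero with the following property. If $r\notin\cE$ and the hole $H=H_r$ satisfies $\underline\alpha(H)<\alpha_\infty$, then there are $\alpha\ge0$ and integers $d\ge0$, $p\ge1$, $q\ge1$ for which the following hold.
\begin{enumerate}
\item \emph{Survival probability.} There is a $p$-periodic sequence $c_N>0$ such that
\[
\zeta(X_N)=N^de^{-\alpha N}\bigl(c_N+O(N^{-1})\bigr).
\]
If $d=0$, the error term $O(N^{-1})$ is exponentially small.

\item \emph{Yaglom limit.} As $N\to\infty$ with $N\equiv j \pmod p$, the measures $T^N_*\zeta_N$ converge weakly to a probability measure $\eta_j$. If $\pi\circ F=T\circ\pi$ everywhere, then $\eta=\sum_{j<p}c_j\eta_j$ is conditionally invariant: $T_*(\eta|_{M\setminus H})=e^{-\alpha}\eta$.

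\item \emph{Conditional normal approximation.} There are probability measures $\mu_1,\dots,\mu_q$ on $M\setminus H$, and a random vector $(i_0,\dots,i_d)$ of distinct indices in $\{1,\dots,q\}$ whose law depends only on $N$ modulo $p$, with the following property. Let $(D_0,\dots,D_d)$ be uniform on the simplex $\{D_k\ge0,\ \sum_kD_k=1\}$ and let $Z$ be standard normal, all three being independent. For a H\"older function $f:M\to\RR$, put
\[
\mathbf m=\sum_{k=0}^dD_k\,\mu_{i_k}(f),\qquad \mathbf v=\sum_{k=0}^dD_k\Var_{i_k}(f),
\]
where $\Var_i(f)$ is the variance in the $i$th phase, defined in \eqref{eq:mv}. Then $S_Nf/N$ under $\zeta_N$ converges in law to $\mathbf m$ along each residue class. If all $\Var_i(f)$ are positive, then
\[
\sup_{t\in\RR}\Bigl|\zeta_N(S_Nf\le t)-\mathbb P\bigl(N\mathbf m+\sqrt{N\mathbf v}\,Z\le t\bigr)\Bigr|\le C_fN^{-1/2}.
\]
\end{enumerate}
\end{thmx}

When $q=1$ we have $d=0$, and (3) is the conditional CLT with the Berry--Esseen rate. For uniformly hyperbolic maps, the assumption on the escape rate can be dropped.

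\begin{cor}
Let $T$ be as in Proposition~\ref{p:ex}(1), let $\zeta$ be the normalized volume, and let $\rho$ be H\"older. For all $r$ outside a set of Hausdorff dimension zero, either $X_N$ is empty for some $N$, or (1)--(3) of Theorem~\ref{A} hold for $H_r$.
\end{cor}

\begin{proof}
Let $r_*$ be the supremum of those $r$ for which some forward orbit avoids $H_r$. If $r>r_*$, some $X_N$ is empty by compactness. If $r<r_*$, some orbit keeps a positive distance from $H_r$. Since $T$ is Lipschitz, $X_N$ then contains a ball of radius $e^{-CN}$, and $\underline\alpha(H_r)<\infty=\alpha_\infty$.
\end{proof}

Our second theorem applies to individual holes. Let $\partial_\ep H$ be the set of points within distance $\ep$ of both $H$ and $M\setminus H$.

\begin{thmx}\label{B}
Suppose that Conditions 1--3 hold with $m=\mu$, and let $K_0,\beta>0$. There are $\alpha_*,\ep_*>0$ such that the following hold for every Borel set $H$ with
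\begin{equation}\label{eq:thin}
\mu_T(\partial_\ep H)\le K_0\ep^\beta\qquad\text{for all }\ep>0 .
\end{equation}
\begin{enumerate}
\item If $\underline\alpha(H)<\alpha_*$, then (1)--(3) of Theorem~\ref{A} hold for $H$. When $\tau\equiv1$, one can take $\alpha_*=\frac\beta2\log\frac1\vartheta$.
\item If $\mu_T(H)<\ep_*$, then they hold with $q=1$, $d=0$ and $p=p_0$.
\end{enumerate}
\end{thmx}

If $\mu_T$ has a bounded density, as for billiards, then every hole with piecewise smooth boundary satisfies \eqref{eq:thin} with $\beta=1$ and some $K_0$. No convexity or transversality is required.

\begin{rem}
The polynomial factor and the mixture occur already for Markov holes. For the doubling map of $[0,1]$ with $H=[\frac12,\frac34)$, the binary expansions of survivors begin with $0^i1^{N+1-i}$, so $\Leb(X_N)=(N+2)2^{-N-1}$.

The set $\cE$ cannot be omitted. For the same map, let $H$ be the union over $k\ge0$ of the open dyadic intervals with digits $10^k10^k$. Then $H=H_0$ for $\rho=-\operatorname{dist}(\cdot,M\setminus H)$. For almost every point of $X_N$, the gaps between successive ones in the first $N$ digits strictly decrease. Conversely, each partition $N=n_1+\dots+n_j$ with $n_1>\dots>n_j\ge2$ gives a dyadic interval $10^{n_1-1}\cdots10^{n_j-1}11$ inside $X_N$. By the classical growth rate of partition numbers, $\log\bigl(2^N\Leb(X_N)\bigr)\asymp\sqrt N$. Thus (1) fails at $r=0$.
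\end{rem}

\section{Proof of Theorem \ref{A}}\label{s:A}

We introduce a regularity property of the hole that implies (1)--(3), and show that it holds outside a set of dimension zero.

\subsection{The pressure of surviving words}
Fix a Borel set $H$. For $x\in\Sigma$, let $\mathcal H(x)=\{j<\tau(x_0):\pi(x,j)\in H\}$. The $k$th column of $x$ is \emph{safe} if $\mathcal H(\sigma^kx)=\emptyset$. A word $w$ of length $n$ is \emph{alive} if $w=x_{[1,n]}$ for some $x$ whose columns $1,\dots,n$ are safe. For $s<\alpha_\infty$, put $Z_0(s)=1$ and
\[
Z_n(s)=\sum_{w\text{ alive},\ |w|=n}\mu[w]e^{s\tau(w)},\qquad P(s)=\lim_{n\to\infty}\frac1n\log Z_n(s).
\]
Subwords of alive words are alive, so $Z_{n+n'}\le C_0Z_nZ_{n'}$ by \eqref{eq:qi}, and the limit exists. By H\"older's inequality, $P$ is either identically $-\infty$ or finite and convex.

Put $\tau_n(x)=\tau(x_0)+\dots+\tau(x_n)$ and $A_n=\{x:x_{[1,n-1]}\text{ is alive}\}$, with $A_0=A_1=\Sigma$. Define finite measures on $\Sigma$ by
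\[
\w_{n,s}(B)=\int_{B\cap A_n}e^{s\tau_n}\,d(m+\mu).
\]
For fixed $s\in[0,\alpha_\infty)$ we have $\w_{n,s}(\Sigma)\asymp Z_{n-1}(s)$.

\begin{lem}\label{l:alpha}
If $\underline\alpha(H)<\alpha_\infty$, then $P$ is finite and strictly increasing, and it has a zero $\alpha\in[0,\underline\alpha(H)]$.
\end{lem}

\begin{proof}
If $(x,j)\in\tilde X_N$ and $F^N(x,j)$ lies in column $K$, then $x\in A_K$ and $N+j\le\tau_K(x)$. Summing over $j$ and $K$ gives $e^{sN}\zeta(X_N)\le C_s\sum_K\w_{K,s}(\Sigma)$ for $0<s<\alpha_\infty$. Hence $P(s)\ge0$ whenever $\underline\alpha(H)<s<\alpha_\infty$. Also $P(0)\le0$, and $P(s')-P(s)\ge s'-s$ for $s'>s$ because $\tau\ge1$.
\end{proof}

From now on $\alpha$ denotes this zero. For each $\ep>0$,
\begin{equation}\label{eq:sub}
Z_n(\alpha)\le C_\ep e^{\ep n}.
\end{equation}

\subsection{Regular holes}
Let $R(x)$ be the least $n\ge0$ such that $\mathcal H$ is constant on the cylinder $\{y:y_{[-n,n]}=x_{[-n,n]}\}$, and let $R(x)=\infty$ if there is none. Thus $R$ measures how far one must read in order to decide which points of a column lie in the hole. The events $\{R\le n\}$ and $\{R\ge n\}$ depend only on $x_{[-n,n]}$. Write $R_k=R\circ\sigma^k$.

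\begin{df}
A hole $H$ with $\underline\alpha(H)<\alpha_\infty$ is \emph{regular} if there are $C,b>0$ such that
\begin{equation}\label{eq:reg}
\w_{n,\alpha}(R_k\ge\ell)\le Ce^{-b\ell}\qquad\text{whenever }0\le k\le n\le2\ell .
\end{equation}
\end{df}

\begin{thm}\label{t:abs}
Under Conditions 1--3, every regular hole satisfies (1)--(3) of Theorem~\ref{A}.
\end{thm}

The proof occupies Section~\ref{s:abs}.

\subsection{Completing the proof of Theorem \ref{A}}
We mark objects associated with $H_r$ by a superscript $r$. If $r_0<r$, every word alive for $H_r$ is alive for $H_{r_0}$. Hence $r\mapsto P^r(s)$ is monotone. Let $\mathcal D$ be the countable set of points where it is discontinuous for some rational $s<\alpha_\infty$.

By Condition~3 and the H\"older continuity of $\rho$, there are $C,\kappa>0$ such that, with $\delta_\ell=Ce^{-\kappa\ell}$, for all $r$ and $\ell\ge1$,
\begin{equation}\label{eq:near}
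R^r(x)\ge\ell\quad\Longrightarrow\quad|\rho(\pi(x,j))-r|\le\delta_\ell\ \text{ for some }j<\tau(x_0).
\end{equation}

Fix rational numbers $b>0$, $s\in(0,\alpha_\infty)$ and $r_0$ with $P^{r_0}(s)<b$. Define a measure on $\RR$ by
\[
\xi_\ell(E)=\sum_{0\le k\le n\le2\ell}\int\#\{j<\tau(x_k):\rho(\pi(\sigma^kx,j))\in E\}\,d\w^{r_0}_{n,s}(x).
\]
Choose $s'\in(s,\alpha_\infty)$ with $P^{r_0}(s')<b$. Since $\tau(x_k)e^{s\tau_n}\le Ce^{s'\tau_n}$, we have $\xi_\ell(\RR)\le Ce^{3b\ell}$. Consider
\[
E_\ell=\bigl\{r:\xi_\ell([r-\delta_\ell,r+\delta_\ell])>e^{-b\ell}\bigr\}.
\]
A subset of $E_\ell$ with mutual distances greater than $2\delta_\ell$ has at most $Ce^{4b\ell}$ points. So $E_\ell$ is covered by $Ce^{4b\ell}$ intervals of length $4\delta_\ell$, and $\limsup_\ell E_\ell$ has Hausdorff dimension at most $4b/\kappa$. Let $\cE_b$ be the countable union of these upper limits over all admissible pairs $(s,r_0)$. Then
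\[
\cE=\mathcal D\cup\bigcap_{b\in\mathbb Q,\ b>0}\cE_b
\]
has Hausdorff dimension zero.

Let $r\notin\cE$ with $\underline\alpha(H_r)<\alpha_\infty$, and let $\alpha$ be the zero of $P^r$. Choose $b$ with $r\notin\cE_b$, and then a rational $s>\alpha$ with $P^r(s)<b$. Since $r\notin\mathcal D$, there is a rational $r_0<r$ with $P^{r_0}(s)<b$. We have $\w^r_{n,\alpha}\le\w^{r_0}_{n,s}$. Hence \eqref{eq:near} gives, for all large $\ell$ and $0\le k\le n\le 2\ell$,
\[
\w^r_{n,\alpha}(R^r_k\ge\ell)\le\xi_\ell([r-\delta_\ell,r+\delta_\ell])\le e^{-b\ell}.
\]
Thus $H_r$ is regular, and Theorem~\ref{t:abs} applies. \qed

\section{Proof of Theorem \ref{t:abs}}\label{s:abs}

Throughout this section $H$ is a regular hole.

\subsection{Cuts}
Let $L\ge1$ be an integer and let $\cA_0\subset\cA$ be finite. An integer interval $[k-\ell,k+\ell]$ is \emph{undecided} for $x$ if $L<\ell\le R_k(x)$. A time $t$ is \emph{obstructed within} an interval $J$ if it lies in an undecided interval whose centre is in $J$, or if $x_i\notin\cA_0$ for some $i$ with $|i-t|\le L$. A \emph{cut} of $[0,n]$ is a time $t$ with $L<t<n-L$ that is unobstructed within $[0,n]$. Let $B_n$ be the set of $x$ for which $[0,n]$ has at most $n/2$ cuts.

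\begin{pro}\label{p:cuts}
If $L$ is large enough, and $\cA_0$ is large enough depending on $L$, then there are $s_1\in(\alpha,\alpha_\infty)$ and $C,c>0$ such that $\w_{n,s_1}(B_n)\le Ce^{-cn}$ for all $n$.
\end{pro}

\begin{proof}
The function $s\mapsto\log\w_{n,s}(B_n)$ is convex, and it is at most $C_s(n+1)$ for each $s<\alpha_\infty$. It therefore suffices to prove exponential decay at $s=\alpha$. For large $n$, every $x\in B_n$ satisfies one of the following:
\begin{itemize}
\item[(i)] $R_k\ge n/100$ for some $k\in[0,n]$;
\item[(ii)] the undecided intervals contained in $[1,n-1]$ cover at least $n/5$ times;
\item[(iii)] at least $n/(10L+5)$ letters of $x_{[0,n]}$ lie outside $\cA_0$.
\end{itemize}
Indeed, otherwise at most $(\frac4{100}+\frac15+\frac15)n+O(L)$ times fail to be cuts.

\smallskip
\emph{Case (i).} Fix $k$, put $\ell=\lceil n/100\rceil$, and split $[0,n]$ into $J=[k-\ell,k+\ell]\cap[0,n]$ and at most two other intervals. The event $\{R_k\ge\ell\}$ involves coordinates to the left of $J$ only if $0\in J$, and to the right of $J$ only if $n\in J$. So \eqref{eq:qi} separates the pieces. Applying \eqref{eq:reg} on $J$ and \eqref{eq:sub} on the rest, and summing over $k$, we obtain the bound $C_\ep(n+1)e^{\ep n-bn/100}$.

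\smallskip
\emph{Case (ii).} A minimal subcover of a finite union of intervals splits into two families of pairwise disjoint intervals. Hence there are disjoint undecided intervals in $[1,n-1]$ of total length at least $n/10$. There are at most $n/L$ of them, and their radii add up to at least $n/30$. For large $n$, the number of possible positions of such a family is at most $e^{\ep_Ln}$, where $\ep_L\to0$ as $L\to\infty$.

Fix the positions and apply \eqref{eq:qi} at all endpoints. An interval of radius $\ell$ contributes at most $\w_{2\ell,\alpha}(R_\ell\ge\ell)\le Ce^{-b\ell}$. The gaps carry alive words, and we bound them by \eqref{eq:sub} with $\ep=b/100$. The total is at most
\[
e^{\ep_Ln}\,C^{\,n/L+1}\,e^{bn/100-bn/30},
\]
with $C$ independent of $L$. This decays exponentially when $L$ is large.

\smallskip
\emph{Case (iii).} Put $\ep=\int_{\{x_0\notin\cA_0\}}e^{\alpha\tau(x_0)}\,d\mu$. Applying \eqref{eq:qi} letter by letter, and summing over the positions of the letters outside $\cA_0$, gives the bound $C^{n+1}\ep^{\,n/(10L+5)}$ when $\ep\le1$. This decays exponentially when $\cA_0$ is large.
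\end{proof}

Fix such $L$, $\cA_0$ and $s_1$. For each fixed $\ell$, the proposition gives
\begin{equation}\label{eq:few}
\sum_{n\ge0}\w_{n,s_1}\bigl([0,n]\text{ has at most $\ell$ cuts}\bigr)<\infty .
\end{equation}

\subsection{The renewal decomposition}
The following observation is immediate from the definitions.
\begin{itemize}
\item[$(*)$] A time $t\in[t_1,t_2]$ is unobstructed within $[t_1,t_2]$ if and only if it is unobstructed within both $[t_1,t]$ and $[t,t_2]$. In that case, a time in either half is obstructed within that half if and only if it is obstructed within $[t_1,t_2]$.
\end{itemize}

A \emph{passage of length} $k\ge0$ is a word $\gamma=x_{[-L,k+L]}$ such that $0$ and $k$ are unobstructed within $[0,k]$ and the columns $0,\dots,k-1$ are safe. This is a property of the word alone. Indeed, the requirement on undecided intervals says that
\[
R_i\le\max\{L,\ \min(i,k-i)-1\}\qquad(0\le i\le k),
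\]
which can be read from the word, and then the safety of the columns can be read from it too. The \emph{duration} of $\gamma$ is $\mathsf t(\gamma)=\tau(x_{[0,k)})$.

Passages of length zero are called \emph{states}. They form a finite set $\cV$. A passage goes from the state $x_{[-L,L]}$ to the state $x_{[k-L,k+L]}$. By $(*)$, a passage ending at $v$ and a passage starting at $v$ can always be glued along $v$. Call a passage of positive length \emph{prime} if all times in $(0,k)$ are obstructed within $[0,k]$. Again by $(*)$, every passage factors uniquely into primes. So passages are exactly the paths of a directed graph whose vertices are the states and whose edges are the primes. By \eqref{eq:few},
\begin{equation}\label{eq:prime}
\sum_{\gamma\text{ prime}}\mu[\gamma]\,e^{s_1\mathsf t(\gamma)}<\infty .
\end{equation}

Let $f$ be H\"older on $M$. We first remove its dependence on the past. Put $\hat f(x)=\sum_{j<\tau(x_0)}f(\pi(x,j))$. By Condition~3, this sum and all its partial sums vary by an amount exponentially small in $n$ on each cylinder over $[-n,n]$. Let $x^*$ be obtained from $x$ by replacing its past with a fixed past depending only on the initial vertex of $x_0$. Sinai's argument \cite[Lemma 1.6]{Bo}, which does not use the finiteness of the alphabet, shows that
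\[
\chi(x)=\sum_{k\ge0}\bigl(\hat f(\sigma^kx)-\hat f(\sigma^kx^*)\bigr)
\]
is bounded, and that $\hat f-\chi+\chi\circ\sigma$ depends only on $x_{[0,\infty)}$ and has exponentially decreasing variations. Define $f^\circ(x,j)=f(\pi(x^*,j))$, except at the top of each column, where the value is adjusted so that the column sum is $\hat f-\chi+\chi\circ\sigma$. Then $f^\circ$ is bounded, it depends only on $(x_{[0,\infty)},j)$, and
\begin{equation}\label{eq:cob}
\sup_N\|S_N(f\circ\pi)-S_Nf^\circ\|_\infty<\infty .
\end{equation}
After increasing $\theta$, the partial column sums of $f^\circ$ and the function $\psi\circ\pi$ are uniformly Lipschitz in $x_{[1,\infty)}$.

For $v\in\cV$, let $\Sigma_v\subset\Sigma^+$ be the cylinder of $v$, with coordinates numbered from $-L$. Let $\cB$ be the direct sum over $v\in\cV$ of the Banach spaces of complex Lipschitz functions on $\Sigma_v$. Let $\gamma$ be a passage of length $k$ from $v$ to $v'$. For $y\in\Sigma_{v'}$, let $\gamma y\in\Sigma_v$ be the result of gluing, and let $f_\gamma(y)$ be the sum of $f^\circ$ over the columns $0,\dots,k-1$ of $\gamma y$. For complex $z$ with $|z|\le1$, put
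\[
Q_{\gamma,z}u(y)=\mathbf 1_{\Sigma_{v'}}(y)\,g_k(\gamma y)\,e^{zf_\gamma(y)}\,u(\gamma y).
\]
The functions $\log g_k(\gamma\,\cdot)$ and $f_\gamma$ are uniformly Lipschitz. Moreover $g_k(\gamma y)\asymp\mu[\gamma]$, because $\cV$ is finite. Therefore
\begin{equation}\label{eq:norm}
\|Q_{\gamma,z}\|\le C\mu[\gamma]e^{C|z|\mathsf t(\gamma)},\qquad
\|Q_{\gamma,0}u-u(\gamma y_0)\,Q_{\gamma,0}1\|\le C\mu[\gamma]\,\theta^k\|u\|
\end{equation}
for any $y_0\in\Sigma_{v'}$.

Fix $\ell>L$. Let $\cF_\ell$ be the $\sigma$-algebra on $\Delta$ generated by $(x_{[-\ell,\infty)},j)$, and let $\varphi$ be bounded and $\cF_\ell$-measurable. Given $(x,j)\in\tilde X_N$, let $K$ be the column of $F^N(x,j)$, and consider the cuts of $[0,K]$ that are at most $K-\ell$. By \eqref{eq:few}, the points with no such cut have $m_\Delta$-measure $O(e^{-s_1N})$. For the other points, the first and last such cuts divide the orbit into an initial piece, a passage and a terminal piece. The two outer pieces are described as follows.
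\begin{itemize}
\item An \emph{initial piece of duration $n$}: $(x,j)\in\tilde X_n$ and $F^n(x,j)=(\sigma^tx,0)$ with $t>L$; within $[0,t]$, the time $t$ is unobstructed and all times in $(L,t)$ are obstructed. This event depends only on $(x_{(-\infty,t+L]},j)$.
\item A \emph{terminal piece of duration $n$}: $(x,0)\in\tilde X_n$ and $F^n(x,0)$ lies in a column $K'\ge\ell$; within $[0,K']$, the time $0$ is unobstructed and all times in $(0,K'-\ell]$ are obstructed. This event, and the value of $\varphi(F^n(x,0))$ on it, depend only on $x_{[-L,\infty)}$.
\end{itemize}
By $(*)$, any three pieces with matching states and total duration $N$ fit together to give a point of $\tilde X_N$ with precisely this decomposition.

Restrict the measure $(\psi\circ\pi)e^{zS_nf^\circ}m_\Delta$ to the initial pieces of duration $n$, and push it forward by $x\mapsto x_{[t-L,\infty)}$. Let $I_{n,z}$ be the density of the result with respect to $\mu^+$. Let $V_{n,z}u$ be the $\mu^+$-integral of $u\,e^{zS_nf^\circ}\varphi\circ F^n$ over the terminal pieces of duration $n$. By \eqref{eq:few}, pieces of either kind with duration $n$ have total measure $O(e^{-s_1n})$. Conditioning on $(x_{(-\infty,t+L]},j)$ and using Condition~1, we see that $I_{n,z}\in\cB$ and
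\begin{equation}\label{eq:ends}
\|I_{n,z}\|_{\cB}+\|V_{n,z}\|_{\cB^*}\le Ce^{-(s_1-C|z|)n}.
\end{equation}
The duality between the transfer operator and the shift now gives
\begin{equation}\label{eq:ren}
\int_{\tilde X_N}(\psi\circ\pi)\,e^{zS_Nf^\circ}\varphi\circ F^N\,dm_\Delta
=\sum_{n+\mathsf t(\gamma)+n'=N}V_{n',z}\,Q_{\gamma,z}\,I_{n,z}+O\bigl(e^{-(s_1-C|z|)N}\bigr).
\end{equation}

\subsection{Components and phases}
Let $\cC\subset\cV$ be a strongly connected component of the graph of primes. A passage is \emph{in} $\cC$ if it starts and ends there. Let $U^\cC_{n,z}$ be the sum of $Q_{\gamma,z}$ over the passages in $\cC$ of duration $n$. If $\cC$ contains an edge, let $p_\cC$ be the greatest common divisor of the durations of its closed passages.

\begin{lem}\label{l:comp}
There are $\delta,z_0>0$ such that each component $\cC$ satisfies one of the following, uniformly in $|z|\le z_0$.
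\begin{itemize}
\item[(a)] $\|U^\cC_{n,z}\|\le Ce^{-(\alpha+2\delta)n}$.
\item[(b)] $U^\cC_{n,z}=e^{-n\alpha_\cC(z)}\bigl(\Pi^\cC_{n,z}+O(e^{-\delta n})\bigr)$, where $\alpha_\cC(z)$ and $\Pi^\cC_{n,z}$ are analytic in $z$, $\alpha_\cC(0)=\alpha$, and $\Pi^\cC_{n,z}$ is $p_\cC$-periodic in $n$. Moreover, for $v\in\cC$ and as $s\uparrow\alpha$,
\begin{equation}\label{eq:loop}
\sum_{\gamma\text{ from $v$ to }v}\mu[\gamma]e^{s\mathsf t(\gamma)}\asymp(\alpha-s)^{-1}.
\end{equation}
\end{itemize}
At least one component satisfies (b).
\end{lem}

\begin{proof}
A component without edges satisfies (a). For any other component, work on the summands of $\cB$ indexed by $\cC$ and put
\[
Q(s,z)=\sum_{\gamma\text{ prime in }\cC}e^{s\mathsf t(\gamma)}Q_{\gamma,z}.
\]
By \eqref{eq:prime} and \eqref{eq:norm}, this is analytic for $\operatorname{Re}s<s_1-C|z|$. When $\operatorname{Re}s$ is very negative, unique factorization gives
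\begin{equation}\label{eq:res}
\sum_{n\ge0}e^{sn}U^\cC_{n,z}=(\mathrm{Id}-Q(s,z))^{-1}.
\end{equation}

For real $s$, let $\varrho(s)$ be the spectral radius of $Q(s,0)$. By \eqref{eq:norm} and positivity, $\|Q(s,0)^j\|$ is comparable to the sum of $\mu[\gamma]e^{s\mathsf t(\gamma)}$ over the passages in $\cC$ made of $j$ primes. Hence $\varrho$ is positive, strictly increasing and log-convex, and $Q(s+i\omega,0)$ has spectral radius at most $\varrho(s)$. The second bound in \eqref{eq:norm} approximates $Q(s+i\omega,0)^j$ by a convergent sum of rank one operators, so the essential spectral radius is at most $\theta\varrho(s)$. For $s<\alpha$, the sum of $\mu[\gamma]e^{s\mathsf t(\gamma)}$ over all passages is at most $\sum_kZ_k(s)<\infty$. By continuity, $\varrho(\alpha)\le1$.

If $\varrho(\alpha)<1$, the right-hand side of \eqref{eq:res} is analytic and bounded for small $z$ and for $\operatorname{Re}s$ up to a number greater than $\alpha$. Cauchy's estimate gives (a). Assume from now on that $\varrho(\alpha)=1$, and write $Q=Q(\alpha,0)$.

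\smallskip
\emph{A positive eigenfunction.} The supremum and infimum of $Q^j1$ on each $\Sigma_v$ are uniformly comparable, and $\|Q^j1\|_\infty\asymp\|Q^j\|\ge1$. So the meromorphic function $t\mapsto(\mathrm{Id}-tQ)^{-1}1$ has a pole at $t=1$. Its leading coefficient in powers of $1-t$ is a nonzero function $h\ge0$ with $Qh=h$. On each $\Sigma_v$ it is either zero or bounded away from zero. By strong connectivity, $\inf h>0$. It follows that $\sup_j\|Q^j\|<\infty$.

\smallskip
\emph{The eigenvalue one.} Suppose that $Q(\alpha+i\omega,0)(hu)=hu$ and $\sup|u|=1$. Choose a state $v$ and points $y_n\in\Sigma_v$ with $u(y_n)\to u_*$, where $|u_*|=1$. For each $j$, the number $u(y_n)$ is a convex combination of the numbers $e^{i\omega\mathsf t(\gamma)}u(\gamma y_n)$, where $\gamma$ runs over the passages of $j$ primes in $\cC$ that end at $v$. The coefficient of each fixed $\gamma$ is bounded below in $n$. Hence
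\[
e^{i\omega\mathsf t(\gamma)}u(\gamma y_n)\to u_*\qquad\text{for every passage $\gamma$ in $\cC$ ending at $v$}.
\]
Apply this to the powers of a closed passage $\gamma$ at $v$. Since $u$ is Lipschitz, we get $|e^{ij\omega\mathsf t(\gamma)}u(\gamma^\infty)-u_*|\le C\theta^j$ for all $j$, and so $e^{i\omega\mathsf t(\gamma)}=1$. Thus $\omega\in(2\pi/p_\cC)\ZZ$.

Now let $\omega=0$, and fix a closed passage $\gamma_0$ of positive length in $\cC$, independently of $u$. Applying the same limit to $\gamma_0^j$ followed by a passage to $v$ gives $u(\gamma_0^\infty)=u_*\ne0$. So evaluation at $\gamma_0^\infty$ is injective on the eigenspace. As $Q$ is power bounded, $1$ is an algebraically simple eigenvalue.

Its spectral projection $u\mapsto\nu(u)h$ is the limit of the Ces\`aro means of $Q^j$, so $\nu$ is a positive functional. Strong connectivity and $\nu Q=\nu$ give $\nu(\mathbf 1_{\Sigma_v})>0$ for all $v\in\cC$.

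\smallskip
\emph{Perturbation.} Let $\lambda(s,z)$ be the eigenvalue of $Q(s,z)$ that continues $1$ analytically. Then
\[
\partial_s\lambda(\alpha,0)=\sum_{\gamma\text{ prime in }\cC}\mathsf t(\gamma)\,e^{\alpha\mathsf t(\gamma)}\,\nu(Q_{\gamma,0}h)>0 .
\]
So the equation $\lambda(\alpha_\cC(z),z)=1$ defines an analytic function $\alpha_\cC$. Modulo $p_\cC$, the duration of a passage from $v$ to $v'$ in $\cC$ has the form $\iota(v')-\iota(v)$ for a function $\iota$ on $\cC$. Hence $Q(s+2\pi i/p_\cC,z)$ is conjugate to $Q(s,z)$.

By compactness, for small $\delta$ and $z$ the only singularities of \eqref{eq:res} in $\operatorname{Re}s\le\alpha+2\delta$ are simple poles at the points of $\alpha_\cC(z)+(2\pi i/p_\cC)\ZZ$. Moving the contour in Cauchy's formula past them gives the expansion in (b). Applying \eqref{eq:res} to $\mathbf 1_{\Sigma_v}$ and evaluating on $\Sigma_v$ gives \eqref{eq:loop}.

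\smallskip
\emph{Existence of a component of type (b).} Suppose that all components satisfy (a). A passage changes component at most $\#\cV$ times, and its duration is at least its length. By \eqref{eq:prime}, the sum of $\mu[\gamma]e^{\alpha\mathsf t(\gamma)}$ over all passages of length $k$ is then $O(e^{-ck})$.

Let $x\in A_n\setminus B_n$, and let $t$ and $t'$ be the first and last cuts of $[0,n]$. Then $t'-t\ge n/2-1$. The word $x_{[t-L,t'+L]}$ decides whether the columns between $t$ and $t'$ are safe. This word is alive, so they are safe, and the word is a passage. By \eqref{eq:qi}, \eqref{eq:sub} and Proposition~\ref{p:cuts},
\[
\w_{n,\alpha}(\Sigma)\le Ce^{-cn}+C_\ep n^2e^{\ep n-cn/2}.
\]
For small $\ep$ this contradicts $P(\alpha)=0$.
\end{proof}

The components of type (b) are the \emph{phases}. Number them $1,\dots,q$, and write $\alpha_i(z)$ for the corresponding functions. Let $p$ be the least common multiple of their periods, and let $d+1$ be the largest number of phases visited by one passage.

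In the $i$th phase, the formula
\[
\mathbb P(\gamma_1,\dots,\gamma_j)=e^{\alpha\mathsf t(\gamma)}\,\nu(Q_{\gamma,0}h),\qquad\gamma=\gamma_1\cdots\gamma_j,
\]
defines a stationary sequence of primes, because $Qh=h$ and $\nu Q=\nu$. The mean duration is finite. Gluing the primes and suspending by the duration gives an $F$-invariant probability measure on the orbits that never meet $\tilde H$. Let $\mu_i$ be its image under $\pi$. It does not depend on $f$.

The derivatives $\partial_s\lambda(\alpha,0)$ and $\partial_z\lambda(\alpha,0)$ are the means of the duration and of the sum of $f^\circ$ over one prime. Together with \eqref{eq:cob}, this gives the first of the following formulas, and the second is a definition:
\begin{equation}\label{eq:mv}
\mu_i(f)=-\alpha_i'(0),\qquad\Var_i(f):=-\alpha_i''(0).
\end{equation}
As usual in the spectral method, $\Var_i(f)$ is the asymptotic variance per unit time of the centred sums along this stationary sequence.

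\subsection{Final estimates}
Sort the terms of \eqref{eq:ren} according to the following data: the list $\bi=(i_0,\dots,i_{d'})$ of phases visited by $\gamma$, the durations $\bn=(n_0,\dots,n_{d'})$ spent in them, and the remaining time $l=N-|\bn|$, where $|\bn|=\sum_kn_k$. Let $G_{\bi,\bn,l}(z)$ be the sum of the terms with given data.

This quantity is a sum of products of the operators $U^{i_k}_{n_k,z}$ with a bounded number of other factors. The other factors come from the two outer pieces, from primes joining distinct components, and from components of type (a). After decreasing $\delta$ and $z_0$, each of them is $O(e^{-(\alpha+2\delta)n})$ in its duration $n$, by \eqref{eq:prime}, \eqref{eq:ends} and Lemma~\ref{l:comp}. So the terms that visit no phase contribute $O(e^{-(\alpha+\delta)N})$, and for the others
\begin{equation}\label{eq:G}
e^{\alpha N}G_{\bi,\bn,l}(z)=\Gamma_{\bi,\bn,l}(z)\exp\Bigl(\sum_kn_k\bigl(\alpha-\alpha_{i_k}(z)\bigr)\Bigr).
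\end{equation}
Here $\Gamma_{\bi,\bn,l}$ is analytic for $|z|\le z_0$, and
\begin{equation}\label{eq:Gamma}
|\Gamma_{\bi,\bn,l}(z)|\le Ce^{-\delta l},\qquad
\Gamma_{\bi,\bn,l}(0)=\Gamma^*_{\bi,\bn,l}+O\Bigl(e^{-\delta l}\sum_ke^{-\delta n_k}\Bigr).
\end{equation}
The number $\Gamma^*_{\bi,\bn,l}=O(e^{-\delta l})$ is obtained by keeping only the terms $\Pi$ in Lemma~\ref{l:comp}(b). It depends on $\bn$ only modulo $p$.

\smallskip
\emph{Proof of (1).} Put $z=0$ and first let $d\ge1$. The lists with $d'<d$, and the error terms in \eqref{eq:Gamma}, contribute $O(N^{d-1})$ to the sum of \eqref{eq:G}. For $d'=d$, each residue class modulo $p$ that is compatible with $|\bn|=N-l$ contains
\[
\frac{N^d}{d!\,p^d}+O\bigl((1+l)N^{d-1}\bigr)
\]
vectors $\bn$. Therefore the integral in \eqref{eq:ren} equals
\begin{equation}\label{eq:asy}
N^de^{-\alpha N}\Bigl(\sum_{\bi}c_{\bi,N}(\varphi)+O(N^{-1})\Bigr),\qquad
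c_{\bi,N}(\varphi)=\frac1{d!\,p^d}\sum_{l\ge0}\ \sum_{\substack{\bn\in(\ZZ/p\ZZ)^{d+1}\\|\bn|+l\equiv N}}\Gamma^*_{\bi,\bn,l},
\end{equation}
where $\bi$ runs over lists of $d+1$ phases. If $d=0$, then $n_0=N-l$, and the same formula holds with an exponentially small error.

The numbers $c_{\bi,N}(\varphi)$ are $p$-periodic in $N$. For $\varphi=1$ they are nonnegative, being limits of masses. Put $c_N=\sum_\bi c_{\bi,N}(1)$. It remains to show that $c_N>0$.

The sets $[\gamma]\times\{0\}$, for passages $\gamma$ of duration $N$, are disjoint subsets of $\tilde X_N$. By Condition~1 and the finiteness of $\cV$, we have $m[\gamma]\ge c\,\mu[\gamma]$. Take a passage that visits $d+1$ phases, and insert an arbitrary closed passage at one chosen place in each phase. Distinct choices give distinct passages, so \eqref{eq:loop} yields
\[
\sum_Ne^{sN}\zeta(X_N)\ge c\,(\alpha-s)^{-d-1}\qquad\text{as }s\uparrow\alpha .
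\]
Hence some $c_N$ is positive. Since $\zeta(X_N)$ is nonincreasing, $c_{N-1}\ge e^{-\alpha}c_N$. So all of them are positive.

\smallskip
\emph{Proof of (2).} Let $\tilde\zeta_N$ be the measure $(\psi\circ\pi)m_\Delta$ conditioned on $\tilde X_N$, and put $\lambda_N=F^N_*\tilde\zeta_N$. By \eqref{eq:asy}, $\lambda_N(\varphi)$ converges along $N\equiv j\pmod p$ for every $\ell$ and every bounded $\cF_\ell$-measurable $\varphi$. By the Vitali--Hahn--Saks theorem, the limit is a probability measure on each $\cF_\ell$. By Kolmogorov's theorem, it extends to a probability measure $\tilde\eta_j$ on $\Delta$. If $u$ is continuous on $M$, then $u\circ\pi$ is a uniform limit of such functions $\varphi$. Thus $T^N_*\zeta_N=\pi_*\lambda_N$ converges weakly to $\eta_j=\pi_*\tilde\eta_j$.

To prove conditional invariance, use \eqref{eq:ren} with $\ell=L+1$, $\varphi=1$ and $z=0$. If the last column $K$ has $R_K>\ell'>L$, then the terminal piece, if there is one, has duration at least $\ell'$. By Lemma~\ref{l:comp},
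\[
\Bigl\|\sum_{n+\mathsf t(\gamma)=N'}Q_{\gamma,0}I_{n,0}\Bigr\|\le C(1+N')^de^{-\alpha N'}.
\]
Combining this with \eqref{eq:ends} and (1), we get $\limsup_N\lambda_N(R>\ell')\le Ce^{-(s_1-\alpha)\ell'}$. Outside the set $\{R>\ell'\}\in\cF_{\ell'}$, the function $\mathbf 1_{\tilde H}$ agrees with an $\cF_{\ell'}$-measurable function. We may therefore pass to the limit, on each cylinder, in the identity
\[
F_*\bigl(\lambda_N|_{\Delta\setminus\tilde H}\bigr)=\frac{\zeta(X_{N+1})}{\zeta(X_N)}\,\lambda_{N+1}.
\]
This gives $F_*(c_j\tilde\eta_j|_{\Delta\setminus\tilde H})=e^{-\alpha}c_{j+1}\tilde\eta_{j+1}$. Sum over $j$ and apply $\pi_*$.

\smallskip
\emph{Proof of (3).} Take $\varphi=1$ and $\ell=L+1$, and give the list $\bi$ the probability $c_{\bi,N}(1)/c_N$. By \eqref{eq:mv}, the exponential in \eqref{eq:G} at $z=it/N$ equals $\exp\bigl(it\sum_k\mu_{i_k}(f)n_k/N\bigr)+O(1/N)$. The sum over $\bn$ in each residue class is a Riemann sum over the simplex. Together with \eqref{eq:cob}, this proves the convergence of $S_Nf/N$ to $\mathbf m$.

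Now assume that all the variances are positive. For $\mathbf u\in[0,\infty)^{d+1}$ with $N/2\le|\mathbf u|\le N$, let $\Phi_{\bi,\mathbf u}$ be the normal distribution function with mean $\sum_ku_k\mu_{i_k}(f)$ and variance $\sum_ku_k\Var_{i_k}(f)$. This variance is comparable to $N$. Hence $\Phi_{\bi,\mathbf u}(t)$ is Lipschitz in $(\mathbf u,t)$ with constant $O(N^{-1/2})$. In particular, by \eqref{eq:cob}, it suffices to prove the estimate for $S_Nf^\circ$.

Terms with $d'<d$ or $l>N/2$ have conditional probability $O(1/N)$, and we discard them. For each remaining term, $t\mapsto e^{\alpha N}G_{\bi,\bn,l}(it)$ is the Fourier transform of a positive measure of mass $\Gamma_{\bi,\bn,l}(0)$. Let $\Psi_{\bi,\bn,l}$ be its distribution function. Cauchy's estimate gives $|\Gamma_{\bi,\bn,l}(it)-\Gamma_{\bi,\bn,l}(0)|\le Ce^{-\delta l}|t|$. Expanding the functions $\alpha_{i_k}$ to third order, we find $t_0>0$ such that the Fourier--Stieltjes transforms of $\Psi_{\bi,\bn,l}$ and $\Gamma_{\bi,\bn,l}(0)\Phi_{\bi,\bn}$ differ by at most
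\[
Ce^{-\delta l}\bigl(|t|+N|t|^3\bigr)e^{-cNt^2}\qquad(|t|\le t_0).
\]
Esseen's smoothing inequality \cite[Section XVI.3]{Fe} gives
\[
\|\Psi_{\bi,\bn,l}-\Gamma_{\bi,\bn,l}(0)\,\Phi_{\bi,\bn}\|_\infty\le Ce^{-\delta l}N^{-1/2}.
\]
Sum over all terms and divide by $e^{\alpha N}\zeta(X_N)\asymp N^d$. The total error is $O(N^{-1/2})$. Replacing $\Gamma(0)$ by $\Gamma^*$ costs a further $O(1/N)$.

Finally, by the Lipschitz bound, the average of $\Phi_{\bi,\bn}(t)$ over a residue class in $\{|\bn|=N-l\}$ differs from the average of $\Phi_{\bi,\mathbf u}(t)$ over the simplex $\{|\mathbf u|=N\}$ by $O((1+l)N^{-1/2})$. Summing with the weights in \eqref{eq:asy} proves (3). \qed

\section{Proof of Theorem \ref{B}}\label{s:B}

In this section, constants depend on the closed system and on $K_0$ and $\beta$, but not on $H$.

\subsection{Proof of Theorem \ref{B}(1)}
If $R(x)\ge\ell\ge1$, then $\pi(x,j)\in\partial_{C\vartheta^\ell}H$ for some $j$, by Condition~3. So \eqref{eq:thin} gives
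\begin{equation}\label{eq:Rtail}
\mu(R\ge\ell)\le C\vartheta^{\beta\ell}.
\end{equation}
Fix $s\in(0,\alpha_\infty)$. By \eqref{eq:qi} and H\"older's inequality, for $0\le\alpha<s$ and every Borel set $B$,
\begin{equation}\label{eq:hol}
\int_Be^{\alpha\tau_n}\,d\mu\le\mu(B)^{1-\alpha/s}\,C^{(n+1)\alpha/s}.
\end{equation}
Together, \eqref{eq:Rtail} and \eqref{eq:hol} imply \eqref{eq:reg} when $\alpha$ is small. If $\tau\equiv1$, the left-hand side of \eqref{eq:reg} is at most $Ce^{\alpha(2\ell+1)}\vartheta^{\beta\ell}$, so $\alpha<\frac\beta2\log\frac1\vartheta$ suffices. Since $\alpha\le\underline\alpha(H)$ by Lemma~\ref{l:alpha}, the claim follows from Theorem~\ref{t:abs}. \qed

\subsection{Proof of Theorem \ref{B}(2)}
Call a word $x_{[-\ell,\ell]}$ \emph{good} if the column $0$ is safe at every point of its cylinder. By \eqref{eq:Rtail}, the words that are not good have total measure
\begin{equation}\label{eq:bad}
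\ep_\ell\le C\bigl(\vartheta^{\beta\ell}+\mu_T(H)\bigr).
\end{equation}

\emph{Step 1: the escape rate is small.} We use the counting argument familiar from the Lov\'asz local lemma. Let $a_n$ be the $\mu$-measure of the set where $x_{[k-\ell,k+\ell]}$ is good for all $0\le k<n$, with $a_n=1$ for $n\le0$. By \eqref{eq:qi},
\[
a_n-a_{n+1}\le C_0\ep_\ell\,a_{n-2\ell}.
\]
If $8\ell C_0\ep_\ell\le1$, then $(1-2C_0\ep_\ell)^{2\ell}\ge\frac12$, and induction gives $a_{n+1}\ge(1-2C_0\ep_\ell)a_n$. Since $\zeta(X_N)\ge ca_N$, we obtain $\underline\alpha(H)\le-\log(1-2C_0\ep_\ell)$. Choosing $\ell$ large and then $\ep_*$ small, we can make $\underline\alpha(H)$, and hence $\alpha$, as small as we wish.

For small $\alpha$, the estimates \eqref{eq:Rtail} and \eqref{eq:hol} give \eqref{eq:reg} with fixed $C$ and $b$, and also $Z_n(\alpha)\le e^{bn/100}$. They bound the quantity $\ep$ in case (iii) of Proposition~\ref{p:cuts} independently of $H$. Hence the thresholds for $L$ and $\cA_0$ in that proposition do not depend on $H$.

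\smallskip
\emph{Step 2: one component has almost full measure.} Let $\ep$ be the total measure of the words of length $2L+1$ that are not good or contain a letter outside $\cA_0$. By \eqref{eq:bad}, we can make $L\ep$ as small as we wish by choosing $L$, then $\cA_0$, and then $\ep_*$.

For each ordered pair of vertices of the original graph, fix two words $w,w'$ joining them with $\tau(w')-\tau(w)=p_0$. Let $v,v'$ be independent $\mu$-distributed words of length $2L+1$. Form the three words $vwv'$, $vw'v'$ and $v'wv$, using in each case the connecting word for the appropriate pair of vertices. We have $\mu[vwv']\ge c\,\mu[v]\mu[v']$ with $c$ independent of $L$, and likewise for the other two words.

Therefore, with probability at least $1-CL\ep$, all subwords of length $2L+1$ of the three words are good and have their letters in $\cA_0$. In that case the three words are passages. Then $v$ and $v'$ lie in one component, and its period divides $p_0$. Writing $\mu(\cC)=\sum_{v\in\cC}\mu[v]$, we conclude that
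\[
\sum_{\cC:\ p_\cC\mid p_0}\mu(\cC)^2\ge1-CL\ep .
\]
So some component $\cC_*$ whose period divides $p_0$ has $\mu(\cC_*)\ge1-CL\ep$.

\smallskip
\emph{Step 3: no other component is a phase.} Let $\cC\ne\cC_*$, so that $\mu(\cC)\le CL\ep$. Suppose that $x_{[-L,k+L]}$ is a passage in $\cC$ and that $x\notin B_k$. Then $x_{[t-L,t+L]}\in\cC$ for more than $k/2$ times $t\in[0,k]$. Put $k'=k/(2L+1)$. At least $k'/2$ of these times lie in one residue class modulo $2L+1$, and the corresponding blocks are disjoint. By \eqref{eq:qi}, if $L\ep$ is small, the set of such $x$ has measure at most
\[
(2L+1)\,2^{k'+1}(CL\ep)^{k'/2}\le(4L+2)e^{-k'} .
\]
Decrease $\ep_*$ so that $\alpha$ is small compared with $1/L$. Then \eqref{eq:hol} and Proposition~\ref{p:cuts} show that the sum of $\mu[\gamma]e^{\alpha\mathsf t(\gamma)}$ over all passages in $\cC$ is finite. By \eqref{eq:loop}, $\cC$ is not a phase.

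Hence $\cC_*$ is the only phase. So $q=1$ and $d=0$, and we may take $p=p_0$. \qed

\section{Proof of Proposition \ref{p:ex}}\label{s:ex}

(1) Let $T$ be Anosov. Take a Markov partition of small diameter \cite[Chapter 3]{Bo}, and let $\cA$ be the set of allowed transitions between rectangles. The coding map $\pi$ is H\"older and satisfies $\pi\circ\sigma=T\circ\pi$. Since $T$ is topologically mixing, $p_0=1$. The SRB measure is the image of the Gibbs measure $\mu$ of a H\"older potential \cite[Chapter 4]{Bo}. This gives Conditions~1--3 with $m=\mu$.

The boundaries of the rectangles have zero volume, so the volume lifts to a measure $m$ of full support on $\Sigma$. A past $x_{(-\infty,0)}$ specifies an unstable fibre of a rectangle. The stable and unstable foliations are absolutely continuous, and their holonomies have positive H\"older Jacobians \cite[Chapter III]{Ma}. Hence the conditional measures of the volume on unstable fibres have uniformly H\"older positive densities with respect to leaf volume. The same is true for the SRB measure. Moreover, the leaf volumes on two fibres of one rectangle are related by such a density under the stable holonomy, which preserves $x_{[0,\infty)}$. Since $\mu$ satisfies the initial condition, so does $m$, after increasing $\theta$.

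For an expanding map, use a Markov partition \cite{PU} and let $\pi(x)$ depend only on $x_{[0,\infty)}$. The absolutely continuous invariant measure is the image of a Gibbs measure and has a positive H\"older density. Thus the volume has the form $\psi\cdot\mu_T$, and we take $m=\mu$.

\smallskip
(2) Let $\Lambda$ be Young's set with hyperbolic product structure. Let $\cA$ index its return branches, regarded as loops at a single vertex, and let $\tau$ be the return time. Let $\mu$ be the law of the two-sided itinerary in the natural extension of the return map with its SRB measure. The quotient of the return map along stable leaves has full branches, and its Jacobian and invariant density are log-Lipschitz with respect to the separation time \cite[Section 3]{Y}. This is the Gibbs condition. The exponential tail is Condition~2.

Suppose that two orbits of the return map have the same itinerary on $[-n,n]$. Let $y$ and $y'$ be their positions $n$ returns in the past, and let $y''\in\Lambda$ be the intersection of the stable leaf of $y$ with the unstable leaf of $y'$. Level $j$ of column $0$ is reached after $t\ge n+j$ iterates of $T$. The separation time of $y''$ and $y'$ is at least $t+\tau(x_0)-j+n$. The contraction axiom (P3) and the backward contraction axiom (P4) give
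\[
\operatorname{dist}(T^ty,T^ty'')\le C\vartheta^{\,n+j},\qquad
\operatorname{dist}(T^ty'',T^ty')\le C\vartheta^{\,n+\tau(x_0)-j}.
\]
So the position is almost surely a function $\pi(x,j)$ of the itinerary, and it satisfies the estimate in Condition~3. As $\mu$ has full support and $M$ is compact, $\pi$ extends to all of $\Delta$ with the same estimate. \qed

\end{document}
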